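# The ball and the round sphere are not $C^1$-local systolic maximizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $2n\ge4$ we construct smooth, uniformly convex counterexamples to Viterbo's volume–capacity inequality that converge to the Euclidean ball in $C^{1,\alpha}$ for all $\alpha<1$. Hence the ball is not a local maximizer of the systolic ratio among convex bodies in the Hausdorff topology. This answers a question of Matijević and disproves a conjecture of Haim-Kislev. The same mechanism gives Riemannian metrics on $S^2$, arbitrarily $C^1$-close to the round one, with area $4\pi$ and no closed geodesic of length at most $2\pi$.

## 1. Introduction

### Convex bodies

For a smooth convex body $K\subset\mathbb R^{2n}$, the Ekeland–Hofer–Zehnder capacity $c_{\rm EHZ}(K)$ is the least action of a closed characteristic on $\partial K$. It is monotone under inclusion and extends continuously to all convex bodies. Put
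$$\operatorname{sys}(K)=\frac{c_{\rm EHZ}(K)^n}{n!\,\operatorname{vol}(K)} .$$
Viterbo [Vi] conjectured that $\operatorname{sys}(K)\le1$, the value for the unit ball $B$. The best previous results on the behaviour near $B$, and on the failure of the conjecture, are the following.

* The inequality holds $C^3$-near $B$, by Abbondandolo, Bramham, Hryniewicz and Salomão [ABHS2] for $n=2$ and by Abbondandolo and Benedetti [AB] for all $n$.
* Abbondandolo, Benedetti and Edtmair [ABE], extending [Ed], proved that it holds $C^2$-near $B$, where all normalized capacities coincide. They also gave $C^1$-close counterexamples among star-shaped domains and general contact forms, with no convexity.
* Haim-Kislev and Ostrover [HO] disproved the conjecture using a product of two pentagons, a body far from the ball.

This left open whether the inequality holds for *convex* bodies that are Hausdorff-close to $B$. Matijević [Ma, Question 6] asks whether generalized Zoll convex bodies, of which the ball is the basic example, are local maximizers in the Hausdorff topology. Haim-Kislev [HK, §1.4] conjectures that a smooth convex body is such a local maximizer if and only if it is symplectomorphic to a ball. We show that the ball itself is not one.

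**Theorem A.** *Let $n\ge2$ and $0<\eta<\frac12$. There are $c,C>0$ and smooth convex bodies $K_\varepsilon\subset\mathbb R^{2n}$, defined for all small $\varepsilon>0$, such that:*

1. *$c_{\rm EHZ}(K_\varepsilon)=c_{\rm EHZ}(B)$ and $\operatorname{vol}(K_\varepsilon)\le\operatorname{vol}(B)-c\varepsilon^2$;*
2. *the Hausdorff distance $d_H(K_\varepsilon,B)$ is at most $C\varepsilon^2$, and $\partial K_\varepsilon\to\partial B$ in $C^{1,\alpha}$ for every $\alpha<1$;*
3. *all principal curvatures of $\partial K_\varepsilon$ lie in $[\frac12-\eta,\,C]$.*

In particular the Gromov width of $K_\varepsilon$ is smaller than $c_{\rm EHZ}(K_\varepsilon)$. The size of the violation has the optimal order: for suitable $c',C'>0$ and all small $\delta$,
$$1+c'\delta\le\sup\{\operatorname{sys}(K):d_H(K,B)\le\delta\}\le1+C'\delta .$$
The lower bound is Theorem A. The upper bound follows from $(1-\delta)B\subset K\subset(1+\delta)B$.

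### Riemannian spheres

Babenko asked whether every metric on $S^2$ of area $4\pi$ that is close enough to the round metric $g_0$ has a closed geodesic of length at most $2\pi$ [BM, Question 8.7.2]. Balacheff [Ba] conjectured that it does. The best previous result is [ABHS1]: the answer is yes when the curvature is $\delta$-pinched with $\delta>(4+\sqrt7)/8$, and hence in a $C^2$-neighbourhood of $g_0$. The Calabi–Croke sphere, which is the conjectured global maximizer, is a local maximizer even in the Lipschitz topology [Sa]. To my knowledge, the question for $g_0$ was open in both the $C^0$ and the $C^1$ topology.

**Theorem B.** *There are $c>0$ and smooth functions $\psi_\varepsilon$ on $S^2$, tending to $0$ in $C^{1,\alpha}$ for every $\alpha<\frac12$, such that for small $\varepsilon>0$ the metric $e^{2\psi_\varepsilon}g_0$ has area at most $4\pi-c\varepsilon^2$ and all its closed geodesics are longer than $2\pi$.*

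Rescaling to area $4\pi$ gives a negative answer to Babenko's question in these topologies.

### Method

We use the scheme by which Benedetti and Kang [BK], following [ABHS2], prove the local systolic inequality. Volume corresponds to the Calabi invariant of a return map. Periods correspond to actions of fixed points, and these are the critical values of a generating function. For maps $C^1$-close to the identity, a negative Calabi invariant then forces a fixed point of negative action.

Convexity supplies only a *one-sided* bound on the Hessian of the Hamiltonian. Our new ingredient is an explicit generating function, belonging to a product of three shears, for which the implication fails under such a bound.

On $\mathbb R^{2m}=\mathbb C^m$ let $\lambda=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$ and $\omega=d\lambda$, and let $J$ be multiplication by $-i$. The field $X_H=J\nabla H$ satisfies $\iota_{X_H}\omega=dH$ and
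$$\lambda(X_H)=-\tfrac12\,z\cdot\nabla H. \tag{1}$$
The *action* of a $1$-periodic orbit $z(t)$ is $\oint_z\lambda+\int_0^1H_t(z(t))\,dt$.

**Theorem C.** *For every $m\ge1$ and $\kappa>\pi$ there is a smooth compactly supported $H:\mathbb R/\mathbb Z\times\mathbb R^{2m}\to\mathbb R$ such that*

(i) *$D^2H_t<\kappa I$ everywhere;*

(ii) *every $1$-periodic orbit has non-negative action;*

(iii) *$\iint H\,dz\,dt<0$.*

For $m=1$ the constant $\pi$ is optimal (Section 6). Convexity in Theorem A needs only $\kappa<2\pi$.

Three auxiliary ideas are borrowed. Inserting a rescaled Hamiltonian near a closed orbit comes from [ABHS2, ABE]. Deformations of positive paths in the symplectic group were studied in [LM, Sl]. Adjusting lengths with the Funk transform goes back to [Gu, Ba].

## 2. The generating function

The following lemma underlies all three theorems. It provides a function $h$ of mean zero such that all critical values of $\sum_jh(u_j)-\frac12(u_1+u_2+u_3)^2$ are positive.

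**Lemma 1.** *For every $A>2$ there are $\sigma_0>0$ and a real trigonometric polynomial $h$ of period $1$ and mean zero, with $h''<A$, such that*
$$h'(u_1)=h'(u_2)=h'(u_3)=p,\qquad u_1+u_2+u_3\equiv p \pmod 1 \tag{2}$$
*implies $h(u_1)+h(u_2)+h(u_3)-p^2/2\ge\sigma_0$.*

*Proof.* Fix $\beta\in(0,1)$ with $2+3\beta<A$. Let $f$ be the even $1$-periodic function with
$$f(\tfrac12+t)=t^2+\beta t^4\qquad(|t|\le\tfrac12).$$
It has concave corners at the integers, where it takes the value $D=\frac14+\frac\beta{16}$. Moreover
$$3\int_0^1f=\frac14+\frac{3\beta}{80}=D-\frac\beta{40}. \tag{3}$$

Call $(u_1,u_2,u_3,p)$ a *generalized solution* if $|p|\le1+\beta/2$, $\sum u_j\equiv p$, and $f'(u_j)=p$ whenever $u_j\notin\mathbb Z$. We claim that every generalized solution satisfies
$$V:=\sum f(u_j)-p^2/2\ge D.$$

Since $f$ is even, we may assume $p\ge0$. Let $k$ be the number of non-integers among the $u_j$. They are all congruent to $\frac12+t$, where $t\in[0,\frac12)$ is determined by $p=2t+4\beta t^3$. The congruence becomes $p-kt\equiv k/2$.

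* If $k=0$, then $p\in\{0,1\}$, so $V\ge3D-\frac12>D$.
* If $k=1$, then $p-t=t+4\beta t^3\in[0,1)$, so $p=t+\frac12$. Hence $V\ge2D+t^2-\frac12(t+\frac12)^2\ge2D-\frac14>D$.
* If $k=2$, then $p-2t=4\beta t^3\in[0,\frac12)$ is an integer. So $t=p=0$ and $V=D$.
* If $k=3$, then $p-3t=-t(1-4\beta t^2)\in(-\frac12,0]$, which is not congruent to $\frac12$. This case does not occur.

This proves the claim.

Let $f_N$ be the Fejér means of $f$. They have the same mean as $f$. They satisfy $|f_N'|\le1+\beta/2$ and $f_N''\le2+3\beta$, because $f$ satisfies these bounds as a distribution. Also $f_N\to f$ uniformly, and $f_N'\to f'$ locally uniformly off $\mathbb Z$.

So every limit of solutions of (2) for $f_N$, with the $u_j$ taken modulo $1$, is a generalized solution. By compactness, for large $N$ all solutions for $f_N$ satisfy $\sum f_N(u_j)-p^2/2\ge D-\beta/80$. By (3), the lemma holds with $h=f_N-\int_0^1f$ and $\sigma_0=\beta/80$. ∎

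## 3. Proof of Theorem C

We may assume $\pi<\kappa<2\pi$. Put
$$k_1=(1,0),\qquad k_2=(-1,-1),\qquad k_3=(0,1).$$
Then $k_1+k_2+k_3=0$ and $k_2\cdot Jk_1=1$. Fix smooth functions $b_1,\dots,b_4\ge0$ on $\mathbb R/\mathbb Z$, each of integral $1$, supported in consecutive disjoint subintervals of $(0,1)$.

We first prove the theorem with $\kappa I$ replaced by a time-dependent matrix $S^1_t$ adapted to the three directions $k_j$. We then pass from $S^1_t$ to $\kappa I$ by composing with a loop of symplectomorphisms.

### 3.1 A family of positive paths

**Lemma 2.** *There are $\delta\in(0,1)$ and a smooth family $S^s_t$, $(s,t)\in[0,1]\times\mathbb R/\mathbb Z$, of positive definite symmetric $2\times2$ matrices with*
$$S^0_t=\kappa I,\qquad S^1_t\ge(2+\delta)\sum_{j=1}^3b_j(t)\,k_jk_j^T+\delta I,$$
*such that the solutions of $\partial_t\Gamma^s_t=JS^s_t\Gamma^s_t$, $\Gamma^s_0=I$, satisfy $\Gamma^s_1=e^{\kappa J}$ for all $s$.*

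*Proof.* For a symmetric matrix $M$ consider
$$S_t=(2+\delta)\sum_{j=1}^3b_j(t)\,k_jk_j^T+b_4(t)M+\delta I$$
and the corresponding path $\Gamma_t$. For $\delta=0$ the path begins with the three shears $z\mapsto z+2(k_j\cdot z)Jk_j$. They act by
$$(1,0)\mapsto(1,-2)\mapsto(-1,0)\mapsto(-1,0),\qquad(0,1)\mapsto(0,1)\mapsto(2,-1)\mapsto(0,-1).$$
Hence $\Gamma_1=-e^{JM}$. For $M=(\kappa-\pi)I$ this equals $e^{\kappa J}$, and the vector $(1,0)$ turns clockwise through the total angle $\kappa$.

Since $0<\kappa-\pi<\pi$, the map $M\mapsto e^{JM}$ is a local diffeomorphism into $SL_2(\mathbb R)$ at this point. By the implicit function theorem, for small $\delta>0$ there is $M>0$ such that $\Gamma_1=e^{\kappa J}$, with the same total angle. Fix these and set $S^1=S$.

In complex notation, write
$$\Gamma_tz=\frac{(1+|\zeta|^2)e^{-i\vartheta}z+2\zeta\bar z}{1-|\zeta|^2},$$
with smooth functions $\vartheta(t)\in\mathbb R$ and $|\zeta(t)|<1$ that vanish at $t=0$. The total angle gives $\vartheta(1)=\kappa$. The identity $\Gamma_{t+1}=\Gamma_te^{\kappa J}$ then becomes
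$$\vartheta(t+1)=\vartheta(t)+\kappa,\qquad\zeta(t+1)=e^{i\kappa}\zeta(t). \tag{4}$$
The determinant of $z\mapsto az+b\bar z$ is $|a|^2-|b|^2$. Therefore
$$\det S_t=\det\partial_t\Gamma_t=\frac{(1+|\zeta|^2)^2\vartheta'^2-4|\zeta'|^2}{(1-|\zeta|^2)^2}. \tag{5}$$
As $\det S_t>0$ and $\vartheta(1)>0$, we get $\vartheta'>2|\zeta'|/(1+|\zeta|^2)$.

Define $\Gamma^s$ by the same formula, using
$$\zeta^s=s\zeta,\qquad\vartheta^s=(1-c_s)\kappa t+c_s\vartheta,\qquad c_s=\frac{2s}{1+s^2}.$$
These functions satisfy (4). So $\Gamma^s_1=e^{\kappa J}$, and the symmetric matrix $S^s_t$ generating $\Gamma^s$ is $1$-periodic. From $(1-s^2)(1-|\zeta|^2)\ge0$ we obtain $c_s/(1+|\zeta|^2)\ge s/(1+s^2|\zeta|^2)$. Hence
$$(\vartheta^s)'>\frac{2|(\zeta^s)'|}{1+|\zeta^s|^2}.$$
By (5), $\det S^s_t>0$ for all $s,t$. Since $S^0_t=\kappa I$, all $S^s_t$ are positive definite. ∎

For $m>1$, regard the $k_j$ as vectors in the first factor of $\mathbb R^2\times\mathbb R^{2m-2}$, and replace $S^s_t$ by $S^s_t\oplus\kappa I$. All conclusions of Lemma 2 persist.

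### 3.2 Three shears and their cut-off

**Lemma 3.** *There is a smooth compactly supported $\widetilde H$ satisfying (ii), (iii) and $D^2\widetilde H_t<S^1_t$.*

*Proof.* Take $h$ and $\sigma_0$ from Lemma 1 with $A=2+\delta$, and put
$$G_t(z)=\sum_{j=1}^3b_j(t)\,h(k_j\cdot z)-\frac{\sigma_0}2 .$$
By Lemma 2,
$$c\,D^2G_t\le S^1_t-\delta I\qquad\text{for all }c\in[0,1]. \tag{6}$$

A $1$-periodic orbit of $G$ is a triangle $z_0,z_1,z_2,z_3=z_0$, where
$$z_j=z_{j-1}+p_jJk_j,\qquad p_j=h'(u_j),\qquad u_j=k_j\cdot z_{j-1}=k_j\cdot z_j .$$
Closing up gives $\sum p_jk_j=0$, so $p_1=p_2=p_3=:p$. Then $u_1=k_1\cdot z_0$, $u_2=k_2\cdot z_0+p$ and $u_3=k_3\cdot z_0$. Thus $\sum u_j=p$, and (1) gives $\oint\lambda=-\frac12\sum pu_j=-p^2/2$. By Lemma 1, **every $1$-periodic orbit of $G$ has action at least $\sigma_0/2$, although $G$ has mean $-\sigma_0/2$.**

Since $G$ and $\nabla G$ are bounded, some $N>0$ exceeds the absolute values of the actions of all $1$-periodic orbits of all $cG$, $c\in[0,1]$. Choose smooth functions $\chi_1,\chi_2:\mathbb R\to[0,1]$ such that

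* $\chi_1=1$ on $(-\infty,2]$ and $\chi_1=0$ on $[3,\infty)$;
* $\chi_2=1$ on $[1,4]$ and $\chi_2=0$ outside $(0,5)$.

For large $R$ set
$$r=\frac{|z|-R^2}{R},\qquad\widetilde H_t=\chi_1(r)\,G_t+N\chi_2(r).$$
The first and second derivatives of $\chi_i(r)$ with respect to $z$ are $O(1/R)$. So (6) gives $D^2\widetilde H_t<S^1_t$ for large $R$.

The shell $0\le r\le5$ has negligible volume compared with the ball $|z|\le R^2$. Hence $\iint\widetilde H$, divided by the volume of this ball, tends to $-\sigma_0/2$. This gives (iii).

It remains to check (ii). On $\{r\ge3\}$ the flow rotates each sphere with angular speed $O(R^{-3})$. For large $R$ its $1$-periodic orbits there are constant, with action $N\chi_2\ge0$.

Suppose that for a sequence $R\to\infty$ there are orbits of negative action in $\{r\le3\}$. Their speeds are uniformly bounded. Translate them into a fixed bounded set by elements of $\mathbb Z^2\times\mathbb R^{2m-2}$. This preserves $G$ and $\oint\lambda$. A subsequence then converges in $C^1$, with convergence of actions, to a $1$-periodic orbit of $c_1G+c_2N$. Here $c_1,c_2\in[0,1]$ are constants, and at least one of them equals $1$. If $c_1=1$, the limiting action is at least $\sigma_0/2$. If $c_2=1$, it is positive by the choice of $N$. Both cases are contradictions. ∎

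### 3.3 Changing the frame

Put $\Theta^s_t=e^{\kappa Jt}(\Gamma^s_t)^{-1}$. This family is $1$-periodic in $t$, and $\Theta^0_t=\Theta^s_0=I$. Differentiating $e^{\kappa Jt}=\Theta^s_t\Gamma^s_t$ shows that the path $t\mapsto\Theta^s_t$ is generated by the quadratic Hamiltonian with Hessian
$$\kappa I-(\Theta^s_t)^{-T}S^s_t\,(\Theta^s_t)^{-1}<\kappa I. \tag{7}$$
Let $P_{s,t}$ be the quadratic Hamiltonian generating $s\mapsto\Theta^s_t$ for fixed $t$.

Choose a smooth $\chi_3:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\tau>0$ put
$$c(z)=\chi_3\big(\tau\log(|z|/R_0)\big),\qquad c(0)=1.$$
For each $t$, let $\Lambda_t$ be the time-one map of the Hamiltonian
$$(s,z)\longmapsto c(z)\,P_{s\,c(z),\,t}(z), \tag{8}$$
in which $s$ is the time variable. Then $\Lambda_t$ is a smooth $1$-periodic family of compactly supported symplectomorphisms, with $\Lambda_0=\mathrm{id}$.

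Fix an open ball $\mathcal B$ about $0$ containing the supports of all $\widetilde H_t$. Take $R_0$ so large that all $\Theta^s_t\mathcal B$ lie in $\{|z|<R_0\}$. Then $\Lambda_t=\Theta^1_t$ on $\mathcal B$. Let $L_t$ be the compactly supported Hamiltonian generating $t\mapsto\Lambda_t$.

*Claim. For small $\tau$ we have $D^2L_t<\kappa I$ everywhere.*

Suppose this fails at points $(t_\tau,z_\tau)$ with $\tau\to0$. By (7), $z_\tau\ne0$. Along a subsequence, the functions $z\mapsto c(|z_\tau|z)$ converge in $C^\infty_{\rm loc}(\mathbb R^{2m}\setminus0)$ to a constant $c_0\in[0,1]$, because their derivatives are locally $O(\tau)$.

As $P_{s,t}$ is quadratic, the rescaled map $z\mapsto\Lambda_t(|z_\tau|z)/|z_\tau|$ is the time-one map of (8) with $c(z)$ replaced by $c(|z_\tau|z)$. So it converges to the time-one map of $c_0P_{sc_0,t}$, which is $\Theta_t^{c_0}$. The convergence is $C^\infty_{\rm loc}$ in $(t,z)$ for $z\neq0$, and it holds for the inverses too.

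The generating Hamiltonian of the rescaled loop is $L_t(|z_\tau|z)/|z_\tau|^2$, whose Hessian at $z_\tau/|z_\tau|$ is $D^2L_t(z_\tau)$. Hence a subsequence of $D^2L_{t_\tau}(z_\tau)$ converges to one of the matrices in (7). This contradiction proves the claim.

Now set
$$H_t=L_t+\widetilde H_t\circ\Lambda_t^{-1}.$$
Off $\Lambda_t(\operatorname{supp}\widetilde H_t)$, property (i) is the claim. On $\Lambda_t(\mathcal B)$, (7) and Lemma 3 give
$$D^2H_t=\kappa I-(\Theta^1_t)^{-T}\big(S^1_t-D^2\widetilde H_t\big)(\Theta^1_t)^{-1}<\kappa I .$$

The flow $\varphi^t$ of $H$ is $\Lambda_t$ composed with the flow of $\widetilde H$. So $H$ and $\widetilde H$ have the same time-one map $\varphi$. By Cartan's formula, the function
$$\sigma=\int_0^1\big(\lambda(X_{H_t})+H_t\big)\circ\varphi^t\,dt \tag{9}$$
is the unique compactly supported primitive of $\varphi^*\lambda-\lambda$. It is therefore the same for $H$ and $\widetilde H$. Its values at fixed points are the actions. By (1) and integration by parts, $\int\sigma\,dz=(m+1)\iint H$. Thus (ii) and (iii) pass from $\widetilde H$ to $H$. This proves Theorem C. ∎

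## 4. Proof of Theorem A

Let $m=n-1$ and $\kappa=\pi(1+\eta)$, and take $H$ from Theorem C. We perturb the ball $\{E\le1\}$ of capacity $1$, where $E=\pi|Z|^2$, and dilate by $\sqrt\pi$ at the end.

Write $Z=(Z_0,Z')\in\mathbb C\times\mathbb C^m$. For $Z_0\ne0$ define $\theta\in\mathbb R/\mathbb Z$ and $z\in\mathbb C^m$ by
$$Z_0=|Z_0|e^{2\pi i\theta},\qquad z=e^{-2\pi i\theta}Z'.$$
In the coordinates $(E,\theta,z)$ the standard Liouville form of $\mathbb C^n$ is
$$\lambda_0=E\,d\theta+\lambda(z). \tag{10}$$

**Construction.** On the shell $\frac12\le E\le2$ put $H^\varepsilon(Z)=\varepsilon^2H_\theta(z/\varepsilon)$, extended by zero. It is supported where $|Z'|=O(\varepsilon)$. There the coordinates have bounded derivatives, and
$$dz(\xi)=e^{-2\pi i\theta}\xi'+O(\varepsilon)|\xi|\qquad\text{for }\xi=(\xi_0,\xi').$$
The chain rule gives, for Euclidean derivatives,
$$H^\varepsilon=O(\varepsilon^2),\qquad\nabla H^\varepsilon=O(\varepsilon),\qquad-CI\le D^2H^\varepsilon\le(\kappa+O(\varepsilon))I. \tag{11}$$

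The support of $H^\varepsilon$ lies over an open ball of radius $O(\varepsilon)$ in $\mathbb CP^m$. Choose unitary maps $U_1,\dots,U_{N_\varepsilon}$, with $N_\varepsilon\ge c\,\varepsilon^{-2m}$, that move this ball to pairwise disjoint balls. Call their preimages in the shell *tubes*. Put
$$F_\varepsilon=E-\sum_iH^\varepsilon\circ U_i^{-1},$$
and let $K_\varepsilon$ be the compact region bounded by $\{F_\varepsilon=1\}$.

**Shape.** The summands have disjoint supports, so their sum also satisfies (11). Hence $\partial K_\varepsilon$ is a smooth radial graph. It differs from the sphere by $O(\varepsilon^2)$ in $C^0$, by $O(\varepsilon)$ in $C^1$ and by $O(1)$ in $C^2$. Interpolation gives assertion 2.

The second fundamental form is the restriction of $D^2F_\varepsilon/|\nabla F_\varepsilon|$ to the tangent space. We have
$$D^2F_\varepsilon\ge(2\pi-\kappa-O(\varepsilon))I,\qquad|\nabla F_\varepsilon|=2\sqrt\pi+O(\varepsilon).$$
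After the dilation, the principal curvatures are therefore uniformly bounded and at least $\frac12-\frac\eta2-O(\varepsilon)$. This gives assertion 3. Convexity follows from Hadamard's theorem.

**Volume.** By (10), Lebesgue measure is $dE\,d\theta\,dz$. In each tube the boundary is the graph $E=1+\varepsilon^2H_\theta(z/\varepsilon)$. So the total change of volume is
$$N_\varepsilon\,\varepsilon^{2m+2}\iint H\le-c'\varepsilon^2 .$$

**Capacity.** On this graph, $\lambda_0$ restricts to $(1+\varepsilon^2H_\theta(z/\varepsilon))\,d\theta+\lambda$. Its characteristics are the curves $\theta\mapsto(\theta,\varepsilon\varphi^\theta(z_0))$. They stay in their tube. Outside the tubes the characteristics are Hopf circles, of action $1$.

A closed characteristic in a tube corresponds to a point with $\varphi^k(z_0)=z_0$ for some $k\ge1$. With $\sigma$ as in (9), its action is
$$k+\varepsilon^2\sum_{i=0}^{k-1}\sigma(\varphi^i(z_0)).$$
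For $k=1$ this is at least $1$, by (ii). For $k\ge2$ it is at least $2(1-\varepsilon^2\max|\sigma|)>1$. Thus $c_{\rm EHZ}(K_\varepsilon)=1$, and assertion 1 follows. ∎

## 5. Proof of Theorem B

A Riemannian metric cannot be modified only near a single orbit in phase space. Instead we realize the three shears by three families of fine ripples. To leading order, a ripple affects only the geodesics tangent to it. Throughout this section, $h$ and $\sigma_0$ are given by Lemma 1 with $A=3$.

### 5.1 Stationary phase

For a trigonometric polynomial $F$ of period $1$ and mean zero, define the improper integrals
$$\mathcal T_\pm F(u)=\int_{\mathbb R}F(u\pm r^2/2)\,dr .$$
They converge uniformly in $u$. By Fresnel's formula, $\mathcal T_\pm$ multiplies $e^{2\pi iku}$ by $|k|^{-1/2}e^{\pm i\pi\operatorname{sgn}(k)/4}$. So it is a bijection on real trigonometric polynomials of mean zero, and it commutes with differentiation.

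**Lemma 4.** *On a compact interval $I$, let $\Phi_\varepsilon\to\Phi$ in $C^2$, and let $b_\varepsilon\to b$ uniformly with $b_\varepsilon'$ uniformly bounded. Suppose that $\Phi$ has at most one critical point $t_0$, which is interior and non-degenerate. For subintervals $I'\subset I$ put*
$$\mathcal I_\varepsilon(I')=\varepsilon^{-1/2}\int_{I'}b_\varepsilon\,F(\Phi_\varepsilon/\varepsilon)\,dt .$$

(a) *$\mathcal I_\varepsilon(I')$ is bounded uniformly in $I'$ and small $\varepsilon$. It tends to $0$ uniformly in $I'$ if there is no critical point or if $b(t_0)=0$.*

(b) *If $t_0$ exists, let $t_\varepsilon\to t_0$ be the critical point of $\Phi_\varepsilon$, and let $\pm$ be the sign of $\Phi''(t_0)$. Then*
$$\mathcal I_\varepsilon(I)=b(t_0)\,|\Phi''(t_0)|^{-1/2}\,(\mathcal T_\pm F)\big(\Phi_\varepsilon(t_\varepsilon)/\varepsilon\big)+o(1).$$

*Proof.* Let $F_1$ be a periodic primitive of $F$. On an interval where $\Phi_\varepsilon'\neq0$,
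$$\int b_\varepsilon F(\Phi_\varepsilon/\varepsilon)=\varepsilon\Big[\frac{b_\varepsilon}{\Phi_\varepsilon'}F_1(\Phi_\varepsilon/\varepsilon)\Big]-\varepsilon\int\Big(\frac{b_\varepsilon}{\Phi_\varepsilon'}\Big)'F_1(\Phi_\varepsilon/\varepsilon).$$
If there is no critical point, this is $O(\varepsilon)$.

Otherwise $|\Phi_\varepsilon'|\ge c|t-t_\varepsilon|$ and $|(b_\varepsilon/\Phi_\varepsilon')'|\le C|t-t_\varepsilon|^{-2}$. So the region $|t-t_\varepsilon|\ge R\sqrt\varepsilon$ contributes $O(1/R)$ to $\mathcal I_\varepsilon(I')$. On the remaining region substitute $t=t_\varepsilon+\sqrt\varepsilon\,r$. Uniformly for $|r|\le R$,
$$b_\varepsilon(t)\to b(t_0),\qquad\frac{\Phi_\varepsilon(t)-\Phi_\varepsilon(t_\varepsilon)}\varepsilon\to\frac12\Phi''(t_0)r^2 .$$
Taking $R=1$ gives boundedness. Letting first $\varepsilon\to0$ and then $R\to\infty$ gives the other assertions. ∎

### 5.2 The metrics

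For a unit-speed curve $\gamma$ on $S^2\subset\mathbb R^3$, call $\nu=\gamma\times\gamma'$ its *pole*. Let $C_v$ be the oriented great circle with pole $v$.

Let $a_1,a_2,a_3$ be horizontal unit vectors with sum zero, in counterclockwise order. Put
$$\mu(v)=\det(v,a_j,a_{j+1})=\tfrac{\sqrt3}2v_3 .$$
Fix an open round disc $U\subset S^2$ on whose closure $v_3>0$ and no $\langle a_j,v\rangle$ vanishes. Let $s_j$ be the sign of $\langle a_j,v\rangle$ on $U$. Define
$$\Omega_j=\{q\in S^2:0<\langle a_j,q\rangle<1\},\qquad\phi_j(q)=s_j\sqrt{1-\langle a_j,q\rangle^2}\quad(q\in\Omega_j).$$
The differential $d\phi_j(\xi)=-\langle a_j,q\rangle\langle a_j,\xi\rangle/\phi_j(q)$ vanishes nowhere on $\Omega_j$.

At a critical point of $\phi_j\circ\gamma$ we have $\langle a_j,\gamma'\rangle=0$, so $a_j\in\operatorname{span}(\gamma,\nu)$. If in addition $\nu\in U$, then at this point
$$\phi_j(\gamma)=\langle a_j,\nu\rangle,\qquad-d\phi_j(\nu)\,\gamma'=\langle a_j,\gamma\rangle\,\gamma'=\nu\times a_j. \tag{12}$$

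Along a great circle meeting $\Omega_j$, the function $\phi_j$ has the form $s_j\sqrt{1-\rho^2\cos^2t}$ with $|t|<\pi/2$. So it has at most one critical point in $\Omega_j$. This point is non-degenerate, and the second derivative there has sign $s_j$.

For $v\in U$ the critical point on $C_v$ is the normalized projection $q_j(v)$ of $a_j$ to $v^\perp$. Denote the second derivative there by $\tau_j(v)$. The map $q_j$ is a diffeomorphism from $U$ onto an open subset of $\Omega_j$, with inverse $q\mapsto(a_j-\langle a_j,q\rangle q)/\phi_j(q)$. Since $\mu(v)>0$, the points $q_1(v),q_2(v),q_3(v)$ are distinct and lie in this cyclic order on $C_v$.

Let $\chi:S^2\to[0,1]$ be smooth with support in $U$, and let $w\in C^\infty(S^2)$. Both will be chosen in §5.4. Define $A_j\in C_c^\infty(q_j(U))$ and $f_j$ by
$$A_j(q_j(v))=\frac{\chi(v)}{\mu(v)}\,|\tau_j(v)|^{1/2},\qquad\mathcal T_{s_j}f_j=h .$$
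Set
$$\psi_\varepsilon=\varepsilon^{3/2}\sum_{j=1}^3A_j\,f_j(\phi_j/\varepsilon)+\varepsilon^2w,\qquad g_\varepsilon=e^{2\psi_\varepsilon}g_0 .$$
Then $\|\psi_\varepsilon\|_{C^{1,\alpha}}=O(\varepsilon^{1/2-\alpha})$. Since $f_j$ has mean zero and $d\phi_j\ne0$, integration by parts gives $\int_{S^2}A_jf_j(\phi_j/\varepsilon)=O(\varepsilon)$. Therefore
$$\operatorname{area}(g_\varepsilon)=4\pi+2\varepsilon^2\int_{S^2}w+O(\varepsilon^{5/2}). \tag{13}$$

### 5.3 Short closed geodesics

Put
$$W(v)=\int_{C_v}w,\qquad M=\frac{3\max|h|+\frac12\max|h'|^2}{\inf_U\mu}.$$
The constant $M$ does not depend on $\chi$ or $w$.

**Proposition 5.** *Let $\varepsilon\to0$ along a sequence, and let $\gamma_\varepsilon$ be closed geodesics of $g_\varepsilon$ with lengths $\ell_\varepsilon\le3\pi$. Along a subsequence,*
$$\varepsilon^{-2}(\ell_\varepsilon-2\pi)\to W(v)+\Delta$$
*for some $v$ with $v_3\ge0$ and some $\Delta\ge-M$. Moreover $\Delta=0$ if $\chi(v)=0$, and $\Delta\ge\sigma_0$ if $\chi(v)=1$.*

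*Proof.* **Step 1: the limiting circle.** Parametrize $\gamma_\varepsilon$ by round arclength, with period $T_\varepsilon$ and pole $\nu_\varepsilon$. The geodesic equation reads
$$\gamma_\varepsilon''=-\gamma_\varepsilon+d\psi_\varepsilon(\nu_\varepsilon)\,\nu_\varepsilon,\qquad\nu_\varepsilon'=-d\psi_\varepsilon(\nu_\varepsilon)\,\gamma_\varepsilon' .$$
Here $d\psi_\varepsilon=O(\varepsilon^{1/2})$. So a subsequence converges in $C^2_{\rm loc}$ to a unit-speed parametrization $\gamma$ of some $C_v$. Reversing orientations if necessary, assume $v_3\ge0$.

The periods $T_\varepsilon$ are bounded away from $0$, because $\gamma_\varepsilon''$ is bounded. Any limit of them is a period of $\gamma$ in $(0,3\pi]$. Hence $T_\varepsilon\to2\pi$.

Choose the origin of time to be non-critical for all $\phi_j\circ\gamma$. If $v\in U$, arrange that $\gamma(t_j)=q_j(v)$ with $0<t_1<t_2<t_3<2\pi$.

Put $z_\varepsilon(t)=(\nu_\varepsilon(t)-\nu_\varepsilon(0))/\varepsilon$. Then
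$$z_\varepsilon(t)=-\sum_j\varepsilon^{-1/2}\int_0^tA_j(\gamma_\varepsilon)\,d\phi_j(\nu_\varepsilon)\,\gamma_\varepsilon'\;f_j'\big(\phi_j(\gamma_\varepsilon)/\varepsilon\big)\,dt+O(\varepsilon^{1/2}). \tag{14}$$
For each $j$, split the time interval at non-critical times into finitely many pieces, so that on each piece either $\gamma$ stays in $\Omega_j$ or the integrand vanishes for small $\varepsilon$. The amplitudes in (14) converge uniformly and have bounded derivatives. So Lemma 4 applies, and $z_\varepsilon$ is uniformly bounded on $[0,T_\varepsilon]$.

**Step 2: a formula for the length.** Let $x=\langle\gamma_\varepsilon,\nu_\varepsilon(0)\rangle$. Since $\nu_\varepsilon$ is orthogonal to $\gamma_\varepsilon$ and $\gamma_\varepsilon'$,
$$x=-\varepsilon\langle\gamma_\varepsilon,z_\varepsilon\rangle,\qquad x'=-\varepsilon\langle\gamma_\varepsilon',z_\varepsilon\rangle .$$
The longitude $\vartheta$ about the axis $\nu_\varepsilon(0)$ increases by $2\pi$ along $\gamma_\varepsilon$. The unit-speed condition is $x'^2/(1-x^2)+(1-x^2)\vartheta'^2=1$. It gives
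$$\vartheta'=1+\tfrac12(x^2-x'^2)+O(\varepsilon^4).$$
Integrate this identity, and use $\ell_\varepsilon=T_\varepsilon+\int\psi_\varepsilon(\gamma_\varepsilon)\,dt+O(\varepsilon^3)$. We obtain
$$\begin{aligned}\frac{\ell_\varepsilon-2\pi}{\varepsilon^2}=W(v)&+\frac12\int_0^{T_\varepsilon}\big(\langle\gamma_\varepsilon',z_\varepsilon\rangle^2-\langle\gamma_\varepsilon,z_\varepsilon\rangle^2\big)\,dt\\&+\sum_j\varepsilon^{-1/2}\int_0^{T_\varepsilon}A_j(\gamma_\varepsilon)\,f_j\big(\phi_j(\gamma_\varepsilon)/\varepsilon\big)\,dt+o(1).\end{aligned} \tag{15}$$

**Step 3: the case $\chi(v)=0$.** Suppose that $A_j\ne0$ at a critical point of $\phi_j\circ\gamma$. That point is $q_j(v')$ for some $v'$ with $\chi(v')>0$. The circles $C_v$ and $C_{v'}$ are both tangent there to the level curve of $\phi_j$, so $v=\pm v'$. As $v_3\ge0$, we get $v=v'$.

Hence, if $\chi(v)=0$, all amplitudes vanish at the critical points. Lemma 4(a), applied to (14) and (15), gives $\Delta=0$.

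From now on assume $\chi(v)>0$, and abbreviate $\chi=\chi(v)$ and $\mu=\mu(v)$.

**Step 4: the three shears.** Let $t_{j,\varepsilon}\to t_j$ be the critical point of $\phi_j\circ\gamma_\varepsilon$ near $t_j$. Pass to a subsequence along which
$$\phi_j(\gamma_\varepsilon(t_{j,\varepsilon}))/\varepsilon\to u_j\quad\text{in }\mathbb R/\mathbb Z .$$
By (12), (14) and Lemma 4, $z_\varepsilon$ converges boundedly, away from the $t_j$, to a step function $z$. This function starts at $0$ and jumps at $t_j$ by
$$d_j=\frac\chi\mu\,h'(u_j)\;v\times a_j .$$
Since $z_\varepsilon(T_\varepsilon)=0$, we have $\sum d_j=0$. So the horizontal vector $\sum h'(u_j)a_j$ is parallel to $v$. It must vanish, because $v_3>0$. Therefore
$$h'(u_1)=h'(u_2)=h'(u_3)=:p. \tag{16}$$

The function $\langle a_j,z\rangle$ has no jump at $t_j$. Let $y_j$ be its value there. Since $z=0$ before $t_1$ and after $t_3$,
$$y_1=y_3=0,\qquad y_2=\langle a_2,d_1\rangle=\chi p .$$
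Pair (14) with $a_j$. The $j$-th amplitude acquires the factor $\langle a_j,\gamma_\varepsilon'\rangle$, whose limit vanishes at $t_j$. The other two phases have no critical point near $t_j$. By Lemma 4(a), $\langle a_j,z_\varepsilon\rangle\to y_j$ uniformly near $t_j$.

Using (12) and $\sum a_j=0$, we find
$$\sum_j\frac{\phi_j(\gamma_\varepsilon(t_{j,\varepsilon}))}\varepsilon=\sum_j\frac{\langle a_j,\nu_\varepsilon(t_{j,\varepsilon})\rangle}\varepsilon=\sum_j\langle a_j,z_\varepsilon(t_{j,\varepsilon})\rangle\longrightarrow\chi p .$$
Thus
$$u_1+u_2+u_3\equiv\chi p\pmod1. \tag{17}$$

**Step 5: the limit of (15).** By Lemma 4(b), the sum in the second line of (15) tends to $\frac\chi\mu\sum h(u_j)$.

The integral in the first line tends to $\int_0^{2\pi}(X'^2-X^2)\,dt$, where $X=\langle\gamma,z\rangle$. By (12), $d_j=\frac{\chi p}\mu\langle a_j,\gamma(t_j)\rangle\,\gamma'(t_j)$. So $X$ is continuous, and $X'$ jumps at $t_j$ by $\frac{\chi p}\mu\langle a_j,\gamma(t_j)\rangle$. Elsewhere $X''=-X$, and $X$ vanishes near both endpoints. Integration by parts gives
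$$\int_0^{2\pi}(X'^2-X^2)\,dt=-\frac{\chi p}\mu\sum_j\langle a_j,\gamma(t_j)\rangle X(t_j)=-\frac{\chi p}\mu\sum_jy_j=-\frac{\chi^2p^2}\mu .$$
The middle equality holds because $a_j\in\operatorname{span}(\gamma(t_j),v)$ and $z\perp v$. Altogether,
$$\Delta=\frac\chi\mu\Big(\sum_jh(u_j)-\frac{\chi p^2}2\Big)\ge-M .$$
If $\chi=1$, then (16) and (17) are exactly (2). Lemma 1 then gives $\Delta\ge\sigma_0/\mu\ge\sigma_0$. ∎

### 5.4 Choice of $\chi$ and $w$

Choose a closed round disc $U'\subset U$ so large that
$$\sigma_0\operatorname{area}(U')>M\operatorname{area}(U\setminus U'),$$
and take $\chi=1$ on $U'$. Let $\Delta_-$ be the even function equal to $\sigma_0$ on $\pm U'$, to $-M$ on $\pm(U\setminus U')$, and to $0$ elsewhere. It is Riemann integrable with positive integral. So there is a smooth even function $W$ with
$$W+\Delta_->0\ \text{ everywhere},\qquad\int_{S^2}W<0 .$$

Funk's theorem (see [Gu]) states that every smooth even function on $S^2$ has the form $v\mapsto\int_{C_v}w$ for some smooth $w$. Take such a $w$ for our $W$. Averaging over $v$ gives $2\pi\int w=\int W<0$. By (13), the area of $g_\varepsilon$ is at most $4\pi-c\varepsilon^2$.

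Suppose that, for a sequence $\varepsilon\to0$, the metric $g_\varepsilon$ had a closed geodesic of length at most $2\pi$. Proposition 5 would give
$$0\ge W(v)+\Delta\ge W(v)+\Delta_-(v)>0,$$
which is impossible. This proves Theorem B. ∎

## 6. The constant $\pi$ is optimal in the plane

We use Ivanov's theorem [Iv]: a reversible Finsler metric on $\mathbb RP^2$ whose non-contractible loops all have length at least $\pi$ has Holmes–Thompson area at least $2\pi$, the area of the round metric.

**Proposition 6.** *Let $H:\mathbb R/\mathbb Z\times\mathbb R^2\to\mathbb R$ be smooth and compactly supported, with $D^2H_t<\pi I$. If all its $1$-periodic orbits have non-negative action, then $\iint H\ge0$.*

*Proof.* On the cotangent bundle of the round $\mathbb RP^2$, minus the zero section, $E=\pi|p|$ generates a free circle action of period $1$. Take an equivariant Darboux chart around one orbit in $\{|p|=1\}$ and extend it homogeneously. In the resulting coordinates the canonical one-form is $E\,d\theta+\lambda(z)$.

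After a linear symplectic change of $z$, we may assume that $|dz|^2=y^2+y'^2$ on normal Jacobi fields $y$ at one point of the orbit. Since $y''+y=0$, this holds along the whole orbit. So $dz$ sends the unit tangent vectors of the fibre circles to unit vectors there.

Replace $\{E=\pi\}$ by $\{E=\pi+\varepsilon^2H_\theta(z/\varepsilon)\}$ near this orbit. Make the symmetric change under $p\mapsto-p$ near the reversed orbit. As in (11), the Hessian of the defining function in the unit direction tangent to a fibre curve is $\pi-D^2H(e,e)+O(\varepsilon)$, with $|e|=1$. This is positive for small $\varepsilon$, so the new hypersurface defines a reversible Finsler metric.

The action computation of Section 4 shows that all its closed geodesics have length at least $\pi$. In particular, so does its shortest non-contractible loop. Its Holmes–Thompson area is the volume of the unit codisc bundle divided by $\pi$, which equals $2\pi+\frac2\pi\varepsilon^4\iint H$. Ivanov's theorem gives $\iint H\ge0$. ∎

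Two questions are not settled here. The bodies of Theorem A are not constructed to be centrally symmetric, and Viterbo's inequality for symmetric bodies [HO, Question 1] remains open; Chaidez and Tanny [CT] prove it in $\mathbb R^4$ under quaternion-group symmetry. We also do not know whether Theorem B holds for $\frac12\le\alpha<1$.
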